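# Rational singularities of word maps and the p-adic probabilistic Waring problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $w$ be a nontrivial word of length $\ell$. We prove that on every semisimple group in characteristic zero, the product of $4\ell+4$ independent copies of the word map is flat and its fibers have rational singularities. This answers a question of Glazer–Hendel and Avni–Glazer, with the optimal order of growth in $\ell$. We show that word measures have densities in $L^{1+\epsilon}$, with $\epsilon$ depending only on $\ell$. We also prove the analogue of the Avni–Glazer Fourier decay conjecture for $\mathrm{SL}_n(\mathbb Z_p)$, uniformly in $n$ and $p$.

## 1. Introduction

A word $1\ne w\in F_r$ defines a map $w:G^r\to G$ for every group $G$. Let $\ell=\ell(w)$ be its length. Let $m(w)\le\ell$ be the largest number of occurrences of a single variable, counting both signs. The *convolution* $w_1*w_2$ is the product of two words written in disjoint variables.

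For a compact group $K$, let $\tau_{w,K}$ be the law of $w$ at independent Haar-random elements. For an irreducible representation $\pi$, put $a_{w,K,\pi}=\int\operatorname{tr}\pi\,d\tau_{w,K}$. We identify measures with their densities.

Larsen, Shalev and Tiep [LST] proved that word measures on large finite simple groups mix in $L^\infty$ after $O(\ell^4)$ steps. Avni and Glazer [AG] conjectured the corresponding bound $|a_{w,K,\pi}|\le(\dim\pi)^{1-\epsilon(w)}$ for compact semisimple Lie groups, and proved it for the fundamental representations of $\mathrm{SU}_n$. After further progress in [AGL], the mixing problem for compact Lie groups was recently settled in [CE].

Avni and Glazer regard such statements as analytic consequences of a geometric one. A morphism of smooth varieties is *(FRS)* if it is flat and its fibers are reduced with rational singularities. This property controls pushforward measures over all local fields of characteristic zero at once, whereas the results for compact Lie groups concern only the compact real form. The following questions remained open.

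1. Is $w^{*t}$ (FRS) on every simple algebraic group for $t=C\ell^\alpha$? What is the optimal $\alpha$? ([GH, Question 1.15], [AG, Question 1.11].)
2. Do word measures lie in $L^{1+\epsilon}$, with $\epsilon>0$ depending only on $\ell$? ([GHS, Question 1.15(1)].)
3. Is the $L^\infty$ mixing time on $\mathrm{SL}_n(\mathbb Z/p^k)$ bounded uniformly in $n$, $k$ and large $p$? ([GH, Question 1.3(2)].)

To our knowledge, the best previous results were these.

- For $t=O(\ell^4)$, the map $w^{*t}$ is flat [LST, Theorem 5] and is (FRS) *at the identity tuple* [GH, Theorem C].
- For general words, the global (FRS) bounds and the integrability exponents depended on the group [GHS]. Uniform (FRS) bounds were known for special words such as the commutator [AA, GH].
- For $p$-adic groups, one had $L^1$ mixing in two steps, and bounded density after $O(\ell^4)$ steps on the first congruence subgroup [GH, Theorems L and J].

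We answer all three questions.

**Theorem A.** *Let $G$ be a connected semisimple group over a field of characteristic zero. Let $w_1,\dots,w_t$ be nontrivial words with $m(w_i)\le m$. If $t\ge4m+4$, then $w_1*\dots*w_t$ is (FRS) on $G$. If $G$ is simply connected and $t\ge4m+5$, its fibers are also geometrically irreducible.*

For $\ell\ge2$, the map $(x^\ell)^{*\ell}$ is not flat on $\mathrm{SL}_{2\ell}$ (§5). So the optimal exponent is $\alpha=1$, both for (FRS) and for flatness in characteristic zero.

Let $\mathcal J_w$ be the ideal of maximal minors of $dw$, and let $\operatorname{lct}$ denote the log canonical threshold. For letters $a,b$, let $N_{ab}$ count the cyclic occurrences of $ab$ in the cyclic reduction of $w$. Call $w$ *balanced* if $N_{ab}=N_{b^{-1}a^{-1}}$ for all $a,b$. Balanced words lie in $[F_r,F_r]$.

**Theorem B.** *For every nontrivial word and every $G$ as above, $\operatorname{lct}(\mathcal J_w)\ge1/(2\ell^3)$. Moreover:*

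1. *$\operatorname{lct}(\mathcal J_w)\ge1/(2m(w))$ if $w$ is not balanced, or if the Weyl group contains $-1$;*
2. *$\operatorname{lct}(\mathcal J_w)\ge1/(12\ell)$ if $G$ has no factor of type $A_n$ with $n\ge2$.*

*Over any local field $F$ of characteristic zero, $w$ pushes each smooth compactly supported measure on $G(F)^r$ into $L^{1+\epsilon}$, for every $0\le\epsilon<\operatorname{lct}(\mathcal J_w)$.*

The constant $2$ in (1) is optimal (§5).

**Theorem C.** *There is an absolute constant $C$ such that the following hold for every nontrivial word.*

1. *If $G$ is a simply connected Chevalley group and $t\ge4m(w)+5$, then $\|\tau_{w,G(\mathbb Z_p)}^{*t}-1\|_\infty\to0$ as $p\to\infty$.*
2. *Let $O$ be the ring of integers of any non-Archimedean local field, with residue field of size $q$. Let $K=\mathrm{SL}_n(O)$ with $n\ge C\ell^4$. Then*
$$|a_{w,K,\pi}|\le(\dim\pi)^{1-1/(C\ell^4)}\quad\text{for every irreducible }\pi,\tag{1.1}$$
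*and $\|\tau_{w,K}^{*t}-1\|_\infty\le q^{-n/4}$ for $t\ge C\ell^4$.*
3. *For $K=\mathrm{SL}_n(\mathbb Z_p)$, the bound (1.1) holds for all but finitely many pairs $(n,p)$. For $t\ge C\ell^4$, we have $\|\tau_{w,K}^{*t}-1\|_\infty\to0$ as $n+p\to\infty$.*

We do not claim that the powers $\ell^3$ and $\ell^4$ are optimal.

**Method.** The passage from $\operatorname{lct}(\mathcal J_w)$ to (FRS) is due to Glazer, Hendel and Sodin [GHS]. The difficulty is that the degree of the Jacobian grows with the rank. We show that the singularities of a function on $G$ are controlled by the *coordinates of its leading weight* (Theorem 2.1). For a suitable element of $\mathcal J_w$, these coordinates are bounded independently of the rank. Theorem C(2) has a separate, elementary proof in §6.

## 2. Leading weights and log canonical thresholds

We use the following standard facts [Mu, §1].

- **(L1)** If $f\in\mathcal J$, then $\operatorname{lct}(\mathcal J)\ge\operatorname{lct}(f)$. Also $\operatorname{lct}_0(\prod y_j^{e_j})=1/\max e_j$.
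- **(L2)** For a morphism $\Phi$ of smooth varieties, $\operatorname{lct}_{\Phi(y)}(f)\ge\operatorname{lct}_y(f\circ\Phi)$. This is the restriction theorem applied to the graph of $\Phi$.
- **(L3)** If $P_c(y)$ is a polynomial in $(c,y)$, then $\operatorname{lct}_0(P_c)\ge\operatorname{lct}_0(P_0)$ for $c$ near $0$.

Let $G$ be simply connected and semisimple over $\mathbb C$. Fix a maximal torus $T$, opposite maximal unipotent subgroups $U^\pm$, simple roots $\alpha_i$ and fundamental weights $\omega_i$, for $i\in I$. Put $\rho=\sum\omega_i$, and let $\rho^\vee$ be the sum of the fundamental coweights. Let $\sigma$ be the longest element of the Weyl group.

Write $\mu\le\nu$ if $\nu-\mu$ is a sum of simple roots. Let $V_\nu$ be the irreducible module of highest weight $\nu$, and let $P_\nu$ be the $T$-equivariant projection onto its highest weight line.

For $f\in\mathbb C[G]$, expand
$$f(gth)=\sum_\mu t^\mu f_\mu(g,h)\qquad(g,h\in G,\ t\in T).$$
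The *weights of $f$* are the $\mu$ with $f_\mu\neq0$. A weight is *leading* if it is the unique maximizer of $\langle\cdot,\eta\rangle$ among them, for some strictly dominant real coweight $\eta$.

**Theorem 2.1.** *If $\lambda$ is a leading weight of $f$, then $\lambda$ is dominant and*
$$\operatorname{lct}(f)\ge\frac1{\max_i\langle\lambda,\alpha_i^\vee\rangle}.$$

A related bound is known for divisors on flag varieties; see [Sm]. Our proof uses Bott–Samelson type coordinates, whose leading monomials also appear in [Kn]. Let $\phi_i(y)$ be the element
$$\begin{pmatrix}y&-1\\1&0\end{pmatrix}=\begin{pmatrix}1&y\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}$$
of the subgroup $\mathrm{SL}_2$ attached to $\alpha_i$.

Given indices $i_1,\dots,i_N$ and positive reals $d_1,\dots,d_N$, put
$$\eta_j=\sum_{k\le j}d_k\alpha_{i_k}^\vee,\qquad p_j=\Big\langle\alpha_{i_j},\frac{\eta_{j-1}+\eta_j}2\Big\rangle=\langle\alpha_{i_j},\eta_{j-1}\rangle+d_j.$$
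Call these data a *staircase for* $\eta=\eta_N$ if, for each $i$, the sequence
$$0,\quad(p_j)_{j:\,i_j=i},\quad\langle\alpha_i,\eta\rangle\tag{2.1}$$
is strictly increasing. Staircases can be rescaled and concatenated. The *map* of a staircase is $\phi(y)=\phi_{i_1}(y_1)\cdots\phi_{i_N}(y_N)$.

**Lemma 2.2.** *Every strictly dominant $\eta$ has a staircase whose map $\mathbb C^N\to G$ is surjective.*

*Proof.* Take a reduced expression $\sigma=s_{i_1}\cdots s_{i_N}$. Given numbers $p_j$, define $d_j=p_j-\langle\alpha_{i_j},\eta_{j-1}\rangle$ recursively. If all $p_j=1$, then $\rho^\vee-\eta_j=s_{i_j}(\rho^\vee-\eta_{j-1})$. In that case
$$d_j=\langle s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j},\rho^\vee\rangle>0,\qquad\eta_N=2\rho^\vee.$$
So choosing $p_1<\dots<p_N$ close to $1$ gives a staircase $\Sigma$ for some $\xi$. Its map has image $U^+\dot\sigma$, where $\dot\sigma$ represents $\sigma$. Since $(U^+U^-)^k=G$ for some $k$, the concatenation of $2k$ copies of $\Sigma$ has a surjective map.

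Rescale $\Sigma$ so that $\eta'=\eta-(2k+1)\xi$ is strictly dominant. Write $\eta'=\sum c_i\alpha_i^\vee$, where all $c_i>0$. Concatenate:

- $2k$ copies of $\Sigma$;
- $M$ identical rounds, each with one step of length $c_i/M$ for every $i$;
- one more copy of $\Sigma$.

During the rounds, the value $p_j$ for the index $i$ increases by $\langle\alpha_i,\eta'\rangle/M$ each time. It starts at $\langle\alpha_i,2k\xi\rangle+O(1/M)$ and ends at $\langle\alpha_i,2k\xi+\eta'\rangle+O(1/M)$. Hence (2.1) is strictly increasing for large $M$. ∎

**Lemma 2.3.** *Take a staircase for $\eta$, and give $y_j$ degree $d_j$. On $V_\nu$,*
$$\phi(y)=\prod_jy_j^{\langle\nu,\alpha_{i_j}^\vee\rangle}\,P_\nu+\big(\text{terms of degree}<\langle\nu,\eta\rangle\big).$$

*Proof.* The block of $\phi_i(y)$ from weight $\mu'$ to weight $\mu$ vanishes unless $\mu=s_i\mu'+k\alpha_i$ with $k\ge0$. It is then a constant matrix times $y^k$, and $k=\frac12\langle\mu+\mu',\alpha_i^\vee\rangle$.

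Expand $\phi(y)$ over sequences of weights $\nu-\gamma_0,\dots,\nu-\gamma_N$. Here $\gamma_j\ge0$ and $\gamma_j-\gamma_{j-1}\in\mathbb Z\alpha_{i_j}$. Such a sequence contributes in degree $\langle\nu,\eta\rangle-L$, where summation by parts gives
$$L=\sum_j\Big\langle\frac{\gamma_{j-1}+\gamma_j}2,\eta_j-\eta_{j-1}\Big\rangle=\langle\gamma_N,\eta\rangle-\sum_j\Big\langle\gamma_j-\gamma_{j-1},\frac{\eta_{j-1}+\eta_j}2\Big\rangle.$$

Fix $i$, and write the sequence (2.1) as $q_0<\dots<q_{s+1}$. The coefficient of $\alpha_i$ in $\gamma_j$ can change only at the $s$ steps with $i_j=i$. Call its successive values $c_0,\dots,c_s\ge0$. Their contribution to $L$ is
$$c_sq_{s+1}-\sum_{u=1}^s(c_u-c_{u-1})q_u=\sum_{u=0}^sc_u(q_{u+1}-q_u).$$
Thus $L>0$ unless all $\gamma_j=0$. That sequence gives the displayed term. ∎

*Proof of Theorem 2.1.* Let $\eta$ select $\lambda$. Write $f(g)=\sum_\nu\operatorname{tr}_{V_\nu}(A_\nu g)$ with all $A_\nu\neq0$. If $\nu$ maximizes $\langle\nu,\eta\rangle$ in this sum, then $f_\nu(g,h)=\operatorname{tr}(A_\nu gP_\nu h)$. This is nonzero, because the operators $gP_\nu h$ span $\operatorname{End}V_\nu$. Hence $\lambda$ is the unique such $\nu$, and it is dominant.

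Fix $g,h$ with $f_\lambda(g,h)\ne0$, and take $\phi$ from Lemma 2.2. By Lemma 2.3, the polynomial $P(y)=f(g\phi(y)h)$ has a unique monomial of top degree, namely $\prod_j y_j^{\langle\lambda,\alpha_{i_j}^\vee\rangle}$.

Perturb and rescale the $d_j$ to positive integers, keeping this property, and let $D$ be the top degree. For any $b\in\mathbb C^N$, the polynomials $c^DP\big((b_j+c^{-d_j}y_j)_j\big)$ specialize at $c=0$ to a nonzero multiple of that monomial. By (L3) and (L1), $\operatorname{lct}_b(P)\ge1/\max_i\langle\lambda,\alpha_i^\vee\rangle$. Now apply (L2) and the surjectivity of $\phi$. ∎

## 3. The Jacobian ideal of a word map

The threshold $\operatorname{lct}(\mathcal J_w)$ is unchanged by field extensions and isogenies. For a product of groups, it is the minimum over the factors. So we may assume that $G$ is simple and simply connected over $\mathbb C$.

An inner automorphism of $F_r$ induces an automorphism of $G^r$. So we may also assume that $w=a_1\cdots a_\ell$ is cyclically reduced. Indices of letters are read modulo $\ell$. Let $N_a$ count the occurrences of the letter $a$, and put $\ell_x=N_x+N_{x^{-1}}$.

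We apply §2 to the group $G^r$. Its weights are tuples $\mu=(\mu_x)$ indexed by the variables, and we put $\bar\mu=\sum_x\mu_x$. For a weight $\nu$ of $G$, define
$$\nu^*=-\sigma\nu,\qquad\nu^w=(N_x\nu+N_{x^{-1}}\nu^*)_x.$$
Thus $\rho^w=(\ell_x\rho)_x$. Define $i^*$ by $\omega_{i^*}=\omega_i^*$.

Let $\chi_i$ be the character of $V_{\omega_i}$. Put $\delta=\det(\partial_j\chi_i)$, where $\partial_j$ is the left-invariant vector field given by $\alpha_j^\vee$. This is a sum of matrix coefficients of $\bigotimes_iV_{\omega_i}$. Its restriction to $T$ is anti-invariant under the Weyl group and has top term $t^\rho$. So $\delta|_T$ is the Weyl denominator.

**Lemma 3.1.** *For all regular vector fields $(\xi_j)_{j\in I}$ on $G^r$,*
$$(\delta\circ w)\cdot\det\big(\xi_j(\chi_i\circ w)\big)\in\mathcal J_w.$$

*Proof.* Trivialize the tangent bundle of $G$ by left translation. Let $\mathrm{vol}$ be an invariant volume form and let $\Xi=\bigwedge_id\chi_i$. Let $R$ be the number of roots, and let $\star:\bigwedge^R\mathfrak g\to\bigwedge^{|I|}\mathfrak g$ be the Hodge star of the Killing form. We claim that for some constant $c\ne0$,
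$$\mathrm{vol}\big({\textstyle\bigwedge^R}(\operatorname{Ad}g^{-1}-1)v\wedge u\big)=c\,\Xi_g(\star v)\,\Xi_g(u)$$
for all $v\in\bigwedge^R\mathfrak g$ and $u\in\bigwedge^{|I|}\mathfrak g$.

Both sides are invariant under simultaneous conjugation, so it suffices to take $g\in T$. There $d\chi_i$ vanishes on the root spaces. Use wedges of a Chevalley basis for $u$ and $v$. Both sides vanish unless $v$ is the wedge $v_0$ of all root vectors and $u$ is the wedge of the $\alpha_j^\vee$. In that case both are nonzero constant multiples of $\delta(g)^2$. This proves the claim.

The word map commutes with conjugation. Evaluate $w^*\mathrm{vol}$ on the conjugation fields of the root vectors together with the $\xi_j$. The result lies in $\mathcal J_w$. By the claim with $v=v_0$, it is a nonzero constant times the stated function. ∎

Substitute $x=g_xt_xh_x$ for each variable. Fix a representative $\dot\sigma$, and put
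$$g_{x^{-1}}=h_x^{-1}\dot\sigma,\qquad t_{x^{-1}}=\dot\sigma^{-1}t_x^{-1}\dot\sigma,\qquad h_{x^{-1}}=\dot\sigma^{-1}g_x^{-1}.$$
Then $a=g_at_ah_a$ for every letter $a$, and the $2r$ elements $g_a$ are independent coordinates. Put
$$C_{ab}=h_ag_b=\dot\sigma^{\pm1}g_{a^{-1}}^{-1}g_b.$$
Define $\Delta_\nu$ by $P_\nu gP_\nu=\Delta_\nu(g)P_\nu$, and write $\Delta_i=\Delta_{\omega_i}$.

**Lemma 3.2.** *Let $f$ be a sum of matrix coefficients of modules $V_{\nu'}$ with $\nu'\le\nu$, and suppose $f_\nu\ne0$. Then $\nu^w$ is a weight of $f\circ w$, and all its weights are $\le\nu^w$. For $f=\chi_i$, the top term is*
$$u_i=t^{\omega_i^w}\prod_{j=1}^\ell\Delta_i(C_{a_ja_{j+1}}).$$

*Proof.* In $f(g_{a_1}t_{a_1}C_{a_1a_2}t_{a_2}\cdots t_{a_\ell}h_{a_\ell})$, expand each $t_{a_j}$ into weight projections. All resulting weights are $\le\nu^w$. Equality requires choosing $P_\nu$ every time, which gives the coefficient
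$$f_\nu(g_{a_1},h_{a_\ell})\prod_{j<\ell}\Delta_\nu(C_{a_ja_{j+1}}).$$
Every factor is nonzero, because $h_a$ and $g_b$ are independent whenever $b\ne a^{-1}$. ∎

Given dominant coweights $\zeta_1,\dots,\zeta_s$ of $G$, define a lexicographically ordered degree
$$\deg\mu=(\langle\bar\mu,\zeta_1\rangle,\dots,\langle\bar\mu,\zeta_s\rangle).$$
For $f\in\mathbb C[G^r]$, let $\deg f$ be the largest degree of a weight of $f$. Let $\operatorname{in}f$ be the sum of the terms $t^\mu f_\mu$ of that degree. It is a function on $X=G^r\times T^r\times G^r$.

**Proposition 3.3.** *Suppose the span of the $\chi_i\circ w$ has a basis $(F_i)_{i\in I}$ whose initial forms are algebraically independent. Then there is a dominant weight $\lambda\le\rho^w$ with $\deg\lambda=\sum_i\deg F_i$ and*
$$\operatorname{lct}(\mathcal J_w)\ge\frac1{\max_{x,i}\big(\ell_x+\langle\lambda_x,\alpha_i^\vee\rangle\big)}.$$

*Proof.* We have $(\operatorname{in}F_i)(g,t,h)=(\operatorname{in}F_i)(gt,1,h)$. So the initial forms remain independent at $t=1$. By the Jacobian criterion, $\det(\xi_j\operatorname{in}F_i)\neq0$ for some vector fields $\xi_j$, each right-invariant in $g$ or left-invariant in $h$.

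These fields descend to $G^r$ under $(g,t,h)\mapsto gth$, and they act on each coefficient of $t^\mu$ separately. Hence $f=\det(\xi_jF_i)$ has degree $\sum_i\deg F_i$. It is a constant multiple of $\det(\xi_j(\chi_i\circ w))$, so its weights are $\le\rho^w$.

Choose a leading weight $\lambda$ of $f$ using the functional $\sum_k\epsilon^k\langle\bar\mu,\zeta_k\rangle+\epsilon^{s+1}\langle\mu,\eta\rangle$, with $\eta$ generic and strictly dominant and $\epsilon$ small. Then $\deg\lambda=\deg f$. By Lemma 3.2, $\rho^w+\lambda$ is a leading weight of $(\delta\circ w)f$. Apply Lemma 3.1 and Theorem 2.1. ∎

**Proof of Theorem B(1).** Take $s=1$ and $\zeta_1=\rho^\vee$, so that $\operatorname{in}(\chi_i\circ w)=u_i$. It suffices to show that the $u_i$ are algebraically independent. Proposition 3.3 then gives $\lambda=\rho^w$ and the bound $1/(2m(w))$.

If $-1$ lies in the Weyl group, or if $N_x\ne N_{x^{-1}}$ for some $x$, then the exponents $\omega_i^w$ are linearly independent, and we are done.

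Otherwise $\omega_i^w=\omega_{i^*}^w$, and $e=N_{ab}-N_{b^{-1}a^{-1}}\neq0$ for some $ab$. Let $I'$ contain one element of each pair $\{i,i^*\}$ with $i\ne i^*$. The $u_i$ with $i\notin I'$ have linearly independent exponents, so they are independent over $\mathbb C(g,h)$. It remains to show that the functions $u_i/u_{i^*}\in\mathbb C(g,h)$, for $i\in I'$, are independent.

Fix $g_{a^{-1}}$, and let $g_b$ vary so that $C_{ab}=\prod_{i\in I'}\phi_i(y_i)$. Each simple root is used at most once in this product. So $\Delta_i(C_{ab})$ equals $y_i$ for $i\in I'$, and equals $1$ otherwise. Also $\Delta_i(C_{b^{-1}a^{-1}})$ is a nonzero constant times $\Delta_{i^*}(C_{ab})$, as one checks for $C_{ab}\in U^-TU^+$.

Every other factor in Lemma 3.2 involves some $g_c$ with $c\notin\{a^{-1},b\}$. Fix these $g_c$ generically. Near $y=0$ we then have $u_i/u_{i^*}=y_i^e\cdot(\text{unit})$. These functions are $e$-th powers of local analytic coordinates, so they are independent. ∎

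## 4. Balanced words

Let $w$ be balanced, and discard unused variables. Then $\ell\ge4$ and $2\le r\le\ell/2$. Only types $E_6$, $D_n$ with $n\geq5$ odd, and $A$ remain.

For $\lambda$ as in Proposition 3.3, write $\bar\lambda=\ell\rho-\sum b_i\alpha_i$ with $b_i\ge0$. Since each $\lambda_x$ is dominant,
$$\operatorname{lct}(\mathcal J_w)\ge\frac1{\ell+B},\qquad B=\max_i\langle\bar\lambda,\alpha_i^\vee\rangle.\tag{4.1}$$

### 4.1. Bounded rank

By Borel's theorem [Bo], word maps on semisimple groups are dominant. So Proposition 3.3 applies to the zero degree. If $\theta^\vee$ is the highest coroot, then $B\le\langle\bar\lambda,\theta^\vee\rangle\le\ell\langle\rho,\theta^\vee\rangle$.

This gives the bound $1/(12\ell)$ for $E_6$, and $1/(n\ell)$ for $\mathrm{SL}_n$. The latter suffices when $n<2r\ell$.

### 4.2. Restriction to a subgroup

In the two remaining cases, we choose orthogonal roots $\beta_j$, a subgroup $M$, and a degree as follows.

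- **Type $D_n$, $n$ odd.** The $\beta_j$ are the roots $e_{2i-1}\pm e_{2i}$ with $i\le(n-3)/2$. Take $M=\mathrm{Spin}_6$ on the last three coordinates, $s=1$, and $\zeta_1=\sum_{i\le n-3}\omega_i^\vee$.
- **$\mathrm{SL}_n$, $n\ge2r\ell$.** Let $s$ be maximal with $n-2s+2\ge2r\ell$. For $k\le s$, take $\beta_k=e_k-e_{n+1-k}$ and $\zeta_k=\beta_1^\vee+\dots+\beta_k^\vee$. Take $M=\mathrm{SL}_{n-2s}$ on the middle coordinates.

In both cases the $\zeta_k$ are $*$-invariant and lie in the span of the $\beta_j^\vee$. The simple roots of degree zero are exactly those of $M$. Let $H$ be the product of $M$ and the commuting subgroups $\mathrm{SL}_2$ attached to the $\beta_j$.

Restrict to $g,h\in H^r$. Since $w\in[F_r,F_r]$, the element $w(gth)$ has well-defined components $W_j\in\mathrm{SL}_2$ and $W'\in M$. They depend on separate variables, namely the images of $g,t,h$ in the respective adjoint factors. By Lemma 3.2, $\operatorname{tr}W_j$ has a nonzero top term $v_j$, of weight $(\ell_x\beta_j/2)_x$.

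Consider a constituent of $V_{\omega_i}|_{HT}$ with highest weight $\mu$. Its contribution to $\chi_i\circ w$ has initial form $\prod_jv_j^{\langle\mu,\beta_j^\vee\rangle}\chi^M_\mu(W')$, where $\chi_\mu^M$ is the corresponding character of $M$. This has degree $\ell(\langle\mu,\zeta_k\rangle)_k$.

The weight spaces of $V_{\omega_i}$ of maximal degree form one irreducible $M$-module. So only the constituent with $\mu=\omega_i$ reaches the degree $\deg\omega_i^w$. Therefore
$$\operatorname{in}(\chi_i\circ w)\big|_{g,h\in H^r}=\prod_jv_j^{\langle\omega_i,\beta_j^\vee\rangle}\cdot\chi^M_{\omega_i}(W').\tag{4.2}$$
By Borel's theorem for $M$, the $v_j$ and the fundamental characters of $W'$ are algebraically independent.

In type $D_n$, the matrix $(\langle\omega_i,\beta_j^\vee\rangle)_{i,j\le n-3}$ is invertible. So all the functions (4.2) are independent, and Proposition 3.3 gives $b_i=0$ for $i\le n-3$. Thus $\bar\lambda=((n-1)\ell,\dots,3\ell,c_1,c_2,c_3)$ with $2\ell\ge c_1\ge c_2\ge|c_3|$. Hence $B\le4\ell$, which completes Theorem B(2).

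### 4.3. The group $\mathrm{SL}_n$

For $0\le k\le s$, let $H_k=\mathrm{SL}_2^k\times\mathrm{SL}_{n-2k}$, where the $\mathrm{SL}_2$ factors correspond to $\beta_1,\dots,\beta_k$. Put $X_k=H_k^r\times T^r\times H_k^r$. These irreducible varieties form a chain $X=X_0\supset\dots\supset X_s$. Choose $\dot\sigma\in H_s$.

We use the basis
$$\chi_i\circ w\quad(1\le i<n-s),\qquad\Psi_k=(\chi_k-\chi_{n-k})\circ w\quad(1\le k\le s).$$
By (4.2), the initial forms of the first group are independent on $X_s$.

**Lemma 4.1.** *The function $\operatorname{in}\Psi_k$ vanishes on $X_k$ but not on $X_{k-1}$. Moreover $\deg\Psi_k=\deg\omega_k^w-o_k$, where the coordinates of $o_k$ lie in $[0,\ell]$ and vanish outside positions $k,\dots,k+\ell-2$.*

*Proof.* **Step 1: a universal polynomial.** For $q\ge\ell$, take $q\times q$ matrices of indeterminates $Y_{ab}$, for $b\ne a^{-1}$. Take also diagonal matrices $D_a$ with indeterminate entries $d_{a,p}$. Put
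$$R_q(w)=\operatorname{tr}\prod_{j=1}^\ell D_{a_j}Y_{a_ja_{j+1}},\qquad\Theta_q=R_q(w)-R_q(w^{-1}).$$
The monomials of $R_q$ come from closed paths of $\ell$ indices, and the $Y$-part of a monomial determines its $d$-part.

The monomial of the path $(1,2,\dots,\ell)$ determines the cyclic word. A nontrivial element of a free group is not conjugate to its inverse. So this monomial of $R_q(w)$ survives in $\Theta_q$.

**Step 2: a lower bound for the order.** Write $\operatorname{ord}=-\deg$. Put $z_{a,j}=\alpha_j(t_a)^{-1}$, so that $z_{a^{-1},j}=z_{a,n-j}$. The order of $z_{a,j}$ is the unit vector in position $\min(j,n-j)$, or zero if that position exceeds $s$.

Since $\chi_{n-k}(w)=\chi_k(w^{-1})$, expanding both traces on $\bigwedge^k\mathbb C^n$ gives $\Psi_k=t^{\omega_k^w}\psi_k$, where $\psi_k$ is a polynomial in the $z_{a,j}$.

Set $z_{a,j}=0$ whenever $\min(j,n-j)<k$. The basis vectors that still contribute are $e_1\wedge\dots\wedge e_{k-1}\wedge e_{k-1+p}$ with $1\le p\le q:=n-2k+2$. So $\psi_k$ becomes $\Theta_q$, evaluated at
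$$d_{a,p}=z_{a,k}z_{a,k+1}\cdots z_{a,k+p-2},\qquad Y_{ab}=\text{the corresponding submatrix of }{\textstyle\bigwedge^k}C_{ab}.$$

Give $d_{a,p}$ the resulting order, which is nondecreasing in $p$. Let $o_k$ be the least order of a monomial of $\Theta_\ell$. Its coordinates are as stated in the lemma. The path $(1,\dots,\ell)$ shows in addition that
$$(o_k)_k\le\ell-1.\tag{4.3}$$

The polynomial $\Theta_q$ is invariant under permutations of the indices, and each monomial uses at most $\ell$ indices. Relabeling these as $1,2,\dots$ in increasing order does not raise the order of the monomial. So all monomials of $\Theta_q$ have order at least $o_k$. The terms that we set to zero have a positive coordinate before position $k$, so their order exceeds $o_k$. Hence $\operatorname{ord}\psi_k\ge o_k$.

**Step 3: equality on $X_{k-1}$.** Fix the $\mathrm{SL}_2$ components of all the $g_a$ generically. Then $Y_{ab}$ is a nonzero constant times the middle $q\times q$ block of $C_{ab}$.

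Set also $z_{a,j}=0$ for $\min(j,n-j)\ge k+\ell-1$. What remains is $\Theta_\ell$, evaluated at the upper left $\ell\times\ell$ corners of the $Y_{ab}$. It suffices to show that the entries of these corners are algebraically independent.

Put $c=a^{-1}$, and now let $g_b,g_c\in\mathrm{SL}_q$ denote the middle blocks. Up to an invertible constant matrix, the corner of $Y_{ab}$ is $L_cE_b$. Here $L_c$ consists of the last $\ell$ rows of $g_c^{-1}$, and $E_b$ consists of the first $\ell$ columns of $g_b$.

Prescribe arbitrary invertible values for $L_cE_b$, for all $c\ne b$. Since $q\ge2r\ell$, we can choose the $E_b$ with all their columns jointly independent. We can then solve for matrices $L_c$ with the prescribed products and with $L_cE_c=0$. Each $L_c$ has rank $\ell$ and $q>2\ell$, so the pair $(E_c,L_c)$ comes from some $g_c\in\mathrm{SL}_q$. This proves the independence. Thus $\psi_k|_{X_{k-1}}$ has a nonzero term of order $o_k$.

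**Step 4: vanishing on $X_k$.** On $X_k$ we have $w=W_1\oplus\dots\oplus W_k\oplus W''$ with $W_j\in\mathrm{SL}_2$. The function $c_i=\operatorname{tr}\bigwedge^i(W_1\oplus\dots\oplus W_k)$ is unchanged by inversion. It is a polynomial of degree at most $i$ in the $\operatorname{tr}W_j$. Hence
$$\Psi_k|_{X_k}=\sum_{j\ge1}c_{k-j}\big(\operatorname{tr}{\textstyle\bigwedge^j}W''-\operatorname{tr}{\textstyle\bigwedge^j}(W'')^{-1}\big).$$
Consider only the $k$-th coordinate of the degree. It is at most $\ell$ on the terms of $\operatorname{tr}W_j$, and it is zero on $W''$. So it is at most $\ell(k-1)$ on every term of $\Psi_k|_{X_k}$. On $\operatorname{in}\Psi_k$ it equals $\ell k-(o_k)_k$, which is larger by (4.3). Therefore $\operatorname{in}\Psi_k$ vanishes on $X_k$. ∎

We now argue by dimension, as in Borel's proof of dominance. Map $X$ to $\mathbb C^{n-1}$ by the initial forms of our basis. The image of $X_s$ has dimension at least $n-1-s$. By Lemma 4.1, the closure of the image of $X_{k-1}$ strictly contains that of $X_k$, and both are irreducible. So the image of $X$ has dimension $n-1$, and Proposition 3.3 applies.

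The proposition gives
$$b_j+b_{n-j}=\sum_k(o_k)_j\le\ell(\ell-1)\qquad(j\le s).$$
Put $b_0=b_n=0$. If $j<s$ or $j>n-s$, then
$$\langle\bar\lambda,\alpha_j^\vee\rangle\le\ell+b_{j-1}+b_{j+1}\le2\ell^2.$$
If $s\le j\le n-s$, then dominance and the maximality of $s$ give
$$\langle\bar\lambda,\alpha_j^\vee\rangle\le\langle\bar\lambda,\beta_s^\vee\rangle\le\ell(n-2s+1)+b_{s-1}+b_{n-s+1}\le2r\ell^2+\ell(\ell-1).$$
By (4.1), $\operatorname{lct}(\mathcal J_w)\ge1/((2r+1)\ell^2)\ge1/(2\ell^3)$. This proves all the threshold bounds in Theorem B.

## 5. Integrability and rational singularities

**End of the proof of Theorem B.** By [GHS, Theorem 1.1], a locally dominant $F$-analytic map pushes smooth compactly supported measures into $L^{1+\epsilon}$ whenever $\epsilon$ is less than the $F$-analytic threshold of its Jacobian ideal. A log resolution over $F$ shows that this threshold is at least $\operatorname{lct}(\mathcal J_w)$. ∎

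**Proof of Theorem A.** We may assume that $G$ is split over $\mathbb Q$ and that each $w_i$ is cyclically reduced. We use the criterion of Aizenbud and Avni [AA, Theorem 3.4]. It says that a morphism of smooth $\mathbb Q$-varieties is (FRS) if, over every $p$-adic field $F$, it pushes locally constant compactly supported measures to measures with continuous density. Such measures are linear combinations of product measures, so we need only treat products.

The word $w_1*w_2$ is not balanced. Indeed, let $a$ be the last letter of $w_1$ and $b$ the first letter of $w_2$. Then $N_{ab}=1$ and $N_{b^{-1}a^{-1}}=0$.

By Theorem B(1), each of $w_1*w_2,\ w_3*w_4,\dots$ gives a density in $L^u$, where $u=1+1/(2m+1)$. Since $1-1/u=1/(2m+2)$, Young's inequality shows that a convolution of $2m+2$ such densities is bounded and continuous. Convolving with the remaining factors preserves this. So the map is (FRS).

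Now let $G$ be simply connected and $t\ge4m+5$. The map $\psi=w_2*\dots*w_t$ is flat. Its generic fiber is geometrically irreducible, as is true for any convolution of two nontrivial words ([LST]; [GH, Theorems K and L]).

The fiber of $w_1*\psi$ over $g$ is the base change of $\psi$ along the dominant map $x\mapsto w_1(x)^{-1}g$. It is therefore flat over an irreducible variety, with irreducible generic fiber. Hence it is irreducible. ∎

**Proof of Theorem C(1).** By [GH, Theorem G(2)], a word that is (FRS) with geometrically irreducible fibers on all simply connected semisimple groups satisfies $\sup_k\|\tau_{w,G(\mathbb Z/p^k)}-1\|_\infty\to0$ as $p\to\infty$. Apply this to $w^{*t}$. ∎

**Sharpness of Theorem A.** In $\mathrm{SL}_{2\ell}$, take the diagonal element having each $\ell$-th root of unity as an eigenvalue twice. Its conjugacy class has codimension $4\ell-1$. So the fiber of $(x^\ell)^{*t}$ over $1$ has codimension at most $t(4\ell-1)$. For $\ell\ge2$ and $t\le\ell$, this is less than $\dim\mathrm{SL}_{2\ell}$, and the map is not flat.

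**Sharpness of Theorem B(1).** For $x^\ell$ on $\mathrm{SL}_{k\ell}$, with $k$ even, $\mathcal J_w$ is generated by the function $\prod_{i\ne j}(x_i^\ell-x_j^\ell)/(x_i-x_j)$ of the eigenvalues. Take a regular element having each $\ell$-th root of unity as an eigenvalue of multiplicity $k$. The characteristic polynomial map is smooth there.

On its target, use the elementary symmetric functions of the deviations within each cluster of eigenvalues, with weights $1,\dots,k$. The generator has weighted order at least $k^2\ell(\ell-1)$. The weights sum to at most $\ell k(k+1)/2$. Hence
$$\operatorname{lct}(\mathcal J_{x^\ell})\le\frac{1+1/k}{2(\ell-1)}.$$

## 6. Uniform mixing on $\mathrm{SL}_n(O)$

Let $F$ be the fraction field of $O$, let $\varpi$ be a uniformizer, and let $K=\mathrm{SL}_n(O)$ with $n\ge\max(32,8\ell)$. We use the following observation twice. If $K=K_1\cdots K_M$ is a product of subgroups, then for every finite-dimensional representation $\pi$,
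$$\dim\operatorname{span}\pi(K)\le\prod_i\dim\operatorname{span}\pi(K_i).\tag{6.1}$$

### 6.1. Representations

Put $a=\lfloor n/2\rfloor$. Let $A\cong M_a(O)$ be the group of block matrices $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ in $\mathrm{SL}_{2a}(O)\subseteq K$.

**Lemma 6.1.** *For $2\le k\le n$, the group $K$ is a product of $O((n/k)^2)$ conjugates of $\mathrm{SL}_k(O)$. It is also a product of $M_0$ conjugates of $A$, where $M_0$ is an absolute constant.*

*Proof.* Over a local ring, $K=U^+U^-U^+U^-$, where $U^\pm$ are the unitriangular groups [VSS]. Cut the indices into $O(n/k)$ intervals of length at most $k/2$. Each $U^\pm$ is a product of $O((n/k)^2)$ subgroups, each supported on at most two intervals. This proves the first claim.

By Whitehead's identity, $\operatorname{diag}(g,g^{-1})\in(AA^{\mathsf T}A)^2$ for $g\in\mathrm{GL}_a(O)$. Each matrix $\operatorname{diag}([g,h],1)$ is a product of three such elements. Every element of $\mathrm{SL}_a(O)$ is a product of two commutators [VW]. Now use the first claim with $k=a$. ∎

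The next lemma is a uniform form of the polynomial representation growth established in [AA].

**Lemma 6.2.** *Every nontrivial irreducible $\pi$ has $\dim\pi\ge q^{n/4}$, and*
$$\sum_{\pi\ne1}(\dim\pi)^{-4M_0-3}\le q^{-n/4}.$$

*Proof.* Characters of $A$ correspond to $O$-linear maps $\psi:O^a\to(F/O)^a$. Let $e$ be the length of the image. Building a composition series step by step shows that there are at most $q^{ae}$ possible images. So there are at most $q^{2ae}$ such $\psi$.

The group $\mathrm{GL}_a(O)$ acts transitively on the surjections from $O^a$ onto a given image, and there are at least $q^{ae}/4$ of them. The action factors through $\mathrm{GL}_a(O/\varpi^e)$. So the $\mathrm{SL}_a(O)$-orbit of $\psi$ has at least $q^{(a-3)e}$ elements.

A nontrivial $\pi$ contains some $\psi\ne0$ together with its whole orbit. Hence $\dim\pi\ge q^{a-3}\ge q^{n/4}$.

For $N\ge2$, it also follows that at most $2N^{2a/(a-3)}\le N^4$ characters of $A$ occur in representations of dimension at most $N$. Apply (6.1) to a direct sum of distinct irreducibles of dimension at most $N$. It shows that there are at most $N^{4M_0}$ of them. The sum is therefore at most $\sum_{N\ge q^{n/4}}N^{-3}\le q^{-n/4}$. ∎

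### 6.2. Trajectories of frames

Put $k=\lfloor n/(4\ell)\rfloor$. A *frame* is a pair $E=(X,Y)$ with $X\in M_{n\times k}(O)$, $Y\in M_{k\times n}(O)$ and $YX=1$. The group $K$ acts transitively on frames by $gE=(gX,Yg^{-1})$. The standard frame $E_0$ has stabilizer $H=\mathrm{SL}_{n-k}(O)$.

Write the reduced word as $w=a_\ell\cdots a_1$, and substitute independent Haar-random elements for the variables. Put $E_j=(X_j,Y_j)=a_jE_{j-1}$.

The *defect* of a matrix is the least valuation of its maximal minors. Let $\mathfrak d$ be the larger of the defects of $(X_0|\cdots|X_\ell)$ and $(Y_0^{\mathsf T}|\cdots|Y_\ell^{\mathsf T})$. These matrices have at most $n/2$ columns, and deleting columns does not increase the defect.

The next proof adapts the trajectory method of [LS, AGL].

**Lemma 6.3.** *For every integer $d\ge0$, we have $\mathbb P(\mathfrak d>d)\le4q^{-n(d+1)/(8\ell)}$.*

*Proof.* By the symmetry $g\mapsto(g^{-1})^{\mathsf T}$, it suffices to prove half this bound for the $X_j$. By conjugation invariance, the law of the defect is the same for every $X_0$ whose columns form a basis of a direct summand. Passing to a sublattice only increases the defect. So we may take the columns $v_{1,0},\dots,v_{k,0}$ of $X_0$ to be independent and uniform in $O^n$.

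Reveal the vectors $v_{i,j}=a_j\cdots a_1v_{i,0}$ in lexicographic order. Let $L$ be the saturation of the span of the vectors preceding $v_{i,j}$, and let $d_{i,j}$ be the valuation of $v_{i,j}$ in $O^n/L$. The defect equals $\sum d_{i,j}$. Put $d_{i,-1}=0$. We claim that
$$\mathbb P(d_{i,j}\ge d_{i,j-1}+u\mid\text{past})\le2q^{-un/2}.$$

This is clear for $j=0$. For $j\ge1$, the past determines $a_j$ on a saturated submodule $L_0$, and $a_j$ is Haar-distributed subject to this condition. Since $w$ is reduced, $L_0$ lies in the saturated span of the vectors strictly preceding $v_{i,j-1}$.

So $v_{i,j-1}=v'+\varpi^ev''$, where $v'\in L_0$, the vector $v''$ is primitive modulo $L_0$, and $e\le d_{i,j-1}$. Now $a_jv'\in L$. The vector $a_jv''$ is uniform among the vectors primitive modulo $a_jL_0$, a set of measure at least $1/2$. Since $L$ has rank at most $n/2$, the claim follows.

Put $Z=\sum_{i,j}\max(0,d_{i,j}-d_{i,j-1})$. The claim gives $\mathbb E\,q^{nZ/4}\le(1+4q^{-n/4})^{n/2}\le2$. The defect is at most $2\ell Z$. Apply Markov's inequality. ∎

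**Lemma 6.4.** *Let $R$ be a finite quotient ring of $O$, of size $Q$. For every frame $E$ over $R$,*
$$\mathbb P(E_\ell=E\text{ over }R,\ \mathfrak d\le d)\le4^\ell q^{3n\ell d}\,Q^{-(2nk-k^2)}.$$

*Proof.* Each occurrence of $x^{\pm1}$ gives an arrow $s\to t$, labeled $x$, between consecutive elements of $\{0,\dots,\ell\}$, such that $E_t=xE_s$. Since $w$ is reduced, arrows with the same label have distinct sources and distinct targets. Put $S=\sum_x\ell_x^2$. We consider only trajectories over $R$ that lift to trajectories with $\mathfrak d\le d$.

*The probability of one trajectory.* A variable $x$ must satisfy linear equations $x\mathbf X=\mathbf X'$ and $\mathbf Y'x=\mathbf Y$. Here $\mathbf X$ has $h=k\ell_x$ columns, $\mathbf Y'$ has $h$ rows, and both have defect at most $d$. By Smith normal form, there are at most $Q^{(n-h)^2}q^{2nd}$ solutions in $M_n(R)$. Also $|\mathrm{GL}_n(R)|\ge Q^{n^2}/4$.

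The proportion of solutions is the same in $\mathrm{SL}_n(R)$ as in $\mathrm{GL}_n(R)$. Indeed, since $n>2h$, there are a vector $v$ and a covector $f$ with $\mathbf Yv=0$, $f\mathbf X=0$ and $fv=1$. Right multiplication by an invertible matrix $1+cvf$ preserves the solutions, and its determinant $1+c$ can be any unit.

Multiplying over the variables, the trajectory has probability at most
$$(4q^{2nd})^\ell\,Q^{-2nk\ell+k^2S}.\tag{6.2}$$

*The number of trajectories from $E_0$ to $E$.* Put $\Gamma_{ij}=Y_iX_j$. Each ordered pair of arrows $s\to t$ and $s'\to t'$ with the same label forces $\Gamma_{ss'}=\Gamma_{tt'}$. These relations are the $S$ edges of a graph on $\{0,\dots,\ell\}^2$. Each vertex has at most one edge to the next row and at most one to the previous row. So the components are paths, and there are $(\ell+1)^2-S$ of them.

Suppose a component meets both row $0$ and row $\ell$. Its second coordinate spells the reduced word $w$, so it cannot backtrack. Since $w\ne w^{-1}$, the component is the diagonal. Thus exactly $2\ell+1$ components meet row $0$ or row $\ell$, and $\ell^2-S$ components meet neither.

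There are at most $Q^{nk(\ell-1)}$ choices of $X_1,\dots,X_{\ell-1}$. They determine rows $0$ and $\ell$ of $\Gamma$, which leaves at most $Q^{k^2(\ell^2-S)}$ choices of $\Gamma$. Each of the $k(\ell-1)$ rows of $Y_1,\dots,Y_{\ell-1}$ then has at most $Q^{n-k(\ell+1)}q^d$ choices. So the number of trajectories is at most
$$q^{k\ell d}\,Q^{2nk(\ell-1)-k^2S+k^2}.$$
Multiplying this by (6.2) proves the lemma. ∎

### 6.3. Proof of Theorem C(2) and (3)

Let $(\pi,V)$ be a nontrivial irreducible unitary representation of $K$, of dimension $N$. Let $V_0$ be a nonzero $H$-invariant subspace of least dimension, and put $D=N/\dim V_0$.

Then $V|_H$ has at most $D$ irreducible summands, so $\dim\operatorname{End}_H(V)\le D^2$. This algebra contains $\pi(\mathrm{SL}_k(O))$. By Burnside's theorem, (6.1) and Lemma 6.1, we get $N^2\le D^{2M}$ with $M=O(\ell^2)$. With Lemma 6.2, this gives
$$D\ge N^{1/M}\ge2^{n/(4M)}.\tag{6.3}$$

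Let $\Pi$ be the orthogonal projection onto $V_0$, and put
$$f(g)=\frac{\|\Pi\pi(g)\Pi\|_{\mathrm{HS}}^2}{\dim V_0}\in[0,1].$$
By Schur orthogonality, the Haar mean of $f$ is $1/D$. By conjugation invariance, $\mathbb E\,\pi(w)$ is the scalar $a_{w,K,\pi}/N$. Convexity then gives $|a_{w,K,\pi}/N|^2\le\mathbb Ef(w)$.

Choose $R$ so that $\pi$ factors through $\mathrm{SL}_n(R)$. Since $f$ is right $H$-invariant, it depends only on the frame $gE_0$ over $R$. There are at most $Q^{2nk-k^2}$ such frames, and under Haar measure they are equally likely. Lemmas 6.3 and 6.4 therefore give
$$\mathbb Ef(w)\le4^\ell q^{3n\ell d}D^{-1}+4q^{-n(d+1)/(8\ell)}.$$
Taking $d=\lfloor\log_qD/(6n\ell)\rfloor$, we obtain
$$|a_{w,K,\pi}/N|^2\le4^\ell D^{-1/2}+4D^{-1/(48\ell^2)}.$$

If $n\ge C\ell^4$ with $C$ large, then (6.3) gives $D^{1/(96\ell^2)}\ge5$. The right side is then at most $D^{-1/(96\ell^2)}$. Hence $|a_{w,K,\pi}|\le N^{1-\epsilon}$ with $\epsilon=1/(192\ell^2M)$, which proves (1.1).

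For $t\epsilon\ge4M_0+5$, Fourier inversion and Lemma 6.2 give
$$\|\tau_{w,K}^{*t}-1\|_\infty\le\sum_{\pi\ne1}(\dim\pi)^{2-t\epsilon}\le q^{-n/4}.$$
After enlarging $C$, this proves (2).

For (3), only the finitely many $n<C\ell^4$ remain. Part (1) gives the mixing statement for them. In particular, with $t=4\ell+5$ and $p$ large, Plancherel's formula gives
$$\sum_{\pi\ne1}(\dim\pi)^2\,\Big|\frac{a_{w,K,\pi}}{\dim\pi}\Big|^{2t}<1.$$
So $|a_{w,K,\pi}|\le(\dim\pi)^{1-1/t}$, which implies (1.1). ∎

## References

- **[AA]** A. Aizenbud, N. Avni, *Representation growth and rational singularities of the moduli space of local systems*, Invent. Math. 204 (2016).
- **[AG]** N. Avni, I. Glazer, *On the Fourier coefficients of word maps on unitary groups*, arXiv:2210.04164.
- **[AGL]** N. Avni, I. Glazer, M. Larsen, *Fourier and small ball estimates for word maps on unitary groups*, arXiv:2402.11108.
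- **[Bo]** A. Borel, *On free subgroups of semisimple groups*, Enseign. Math. 29 (1983).
- **[CE]** *Character estimates in compact Lie groups and $L^q$-mixing of word measures*, arXiv:2612.09211.
- **[GH]** I. Glazer, Y. Hendel, *On singularity properties of word maps and applications to probabilistic Waring type problems*, Mem. Amer. Math. Soc. 299 (2024), arXiv:1912.12556.
- **[GHS]** I. Glazer, Y. Hendel, S. Sodin, *Integrability of pushforward measures by analytic maps*, arXiv:2202.12446.
- **[Kn]** A. Knutson, *Frobenius splitting, point-counting, and degeneration*, arXiv:0911.4941.
- **[LS]** M. Larsen, A. Shalev, *Fibers of word maps and some applications*, J. Algebra 354 (2012).
- **[LST]** M. Larsen, A. Shalev, P. H. Tiep, *Probabilistic Waring problems for finite simple groups*, Ann. of Math. 190 (2019).
- **[Mu]** M. Mustață, *IMPANGA lecture notes on log canonical thresholds*, arXiv:1107.2676.
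- **[Sm]** E. Smirnov, *Singularities of divisors on flag varieties via Hwang's product theorem*, arXiv:1609.07771.
- **[VSS]** N. Vavilov, A. Smolensky, B. Sury, *Unitriangular factorizations of Chevalley groups*, J. Math. Sci. 183 (2012).
- **[VW]** L. Vaserstein, E. Wheland, *Commutators and companion matrices over rings of stable rank 1*, Linear Algebra Appl. 142 (1990).
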